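# Propagation of chaos for the planar Keller–Segel system at every sensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ Brownian particles in the plane that emit a diffusing chemical from point sources and climb its gradient. We prove that they converge to the Keller–Segel system for every value of the sensitivity $\chi$, on the whole lifespan of the bounded solution, at rate $N^{-1/2}$ up to logarithms. No cutoff is used, and both the doubly parabolic and the parabolic–elliptic models are covered. If the chemical degrades, the estimate holds for all times, on the diffusive scale, throughout the subcritical range $\chi<8\pi$. For the doubly parabolic model without cutoff, convergence was previously known only for small $\chi$, along subsequences and without a rate.

## 1. Introduction

### 1.1 The model

Fix $\chi>0$ and $\theta,\lambda\ge0$. The Keller–Segel system on $\mathbb R^2$ is
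$$\partial_t\rho=\Delta\rho-\chi\nabla\!\cdot(\rho\nabla c),\qquad \theta\,\partial_tc=\Delta c-\lambda c+\rho. \tag{1}$$
Throughout, $\rho_0$ is a bounded probability density and, if $\theta>0$, $c_0$ is Lipschitz. Put
$$g_u(x)=\frac{e^{-|x|^2/4u}}{4\pi u},\qquad I_t=\{u>0:\theta u\le t\},\qquad \langle t\rangle=1+t .$$
Let $a_t=\chi e^{-\lambda t/\theta}g_{t/\theta}*\nabla c_0$ if $\theta>0$, and $a_t=0$ if $\theta=0$. With $v=\chi\nabla c$, the mild form of (1) is
$$v_t=a_t+\chi\int_{I_t}e^{-\lambda u}\,\nabla g_u*\rho_{t-\theta u}\,du,\qquad \rho_t=g_t*\rho_0-\int_0^t\nabla g_{t-s}*(\rho_sv_s)\,ds. \tag{2}$$
The usual contraction argument in $L^1\cap L^\infty$ gives a unique maximal solution on an interval $[0,T_*)$. Each $\rho_t$ is a probability density, and $\|\rho_t\|_\infty$ is unbounded if $T_*<\infty$.

The particle system is
$$dX^i_t=\sqrt2\,dW^i_t+b_i(t)\,dt,\qquad b_i(t)=a_t(X_t^i)+\frac\chi N\sum_{j\ne i}\int_{I_t}e^{-\lambda u}\,\nabla g_{u+\kappa}(X^i_t-X^j_{t-\theta u})\,du. \tag{3}$$
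The $W^i$ are independent Brownian motions and the $X_0^i$ are i.i.d. with law $\rho_0$. Each particle emits the chemical with profile $g_\kappa$ and follows the field produced by the others. The main case is $\kappa=0$, that of point sources. For $\theta=\lambda=\kappa=0$ the pair force is the attractive Coulomb force $-\chi x/(2\pi N|x|^2)$. We write $\mu_t=\frac1N\sum_i\delta_{X^i_t}$.

Point particles can collapse in finite time, so solutions have a lifetime.

**Definition.** Let $q\in(1,\frac32]$ and $\eta_*>0$. A *solution of class $(q,\eta_*)$* consists of a filtered probability space carrying $W$, a stopping time $\zeta\in(0,\infty]$, and a continuous adapted process $X$ on $[0,\zeta)$, such that almost surely:

1. the integrals in $u$ in (3) converge absolutely for a.e. $t<\zeta$, $\int_0^t|b_i|^q\,ds<\infty$ for $t<\zeta$, and (3) holds on $[0,\zeta)$;
2. if $\zeta<\infty$, then for every $r>0$ there are $t<\zeta$ and $x$ with $\mu_t(B(x,r))\ge\eta_*$.

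Thus a solution may stop only if a macroscopic cluster forms.

### 1.2 Previous results

Budhiraja, Del Moral and Rubenthaler [BDR] asked for a stability theory and a long-time mean-field approximation for such systems. Because of the obstacles in continuous time, they treated a discrete-time model with regular kernels and weak coupling. Budhiraja and Fan [BF] treated continuous time with a fixed smooth source. Stevens [St] derived (1) from a two-species system with a slowly vanishing mollification.

**The case $\theta>0$ without cutoff.** The model comes from Talay and Tomašević [TT], and dimension one was settled in [JTT]. The best result in the plane is due to Fournier and Tomašević [FT1]. For $\chi$ below a threshold $\chi_\theta^*$, they construct the particles and show that limit points of the empirical measure solve (1) weakly. Their bound is $\chi_1^*\ge1.39$, whereas the critical value for (1) is $8\pi\approx25.1$. The same threshold appears in [FT2], where they state that they expect the result for all $\chi<8\pi$, and for larger $\chi$ in some cases.

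**The case $\theta=0$ without cutoff.** Convergence along subsequences is due to Fournier and Jourdain [FJ] for small $\chi$ and to Tardy [Ta1] for $\chi\le8\pi$. On the torus, Bresch, Jabin and Wang [BJW] obtained a rate for $\chi<8\pi$, and [CRS] gives uniform-in-time rates for weaker attraction. In the plane, convergence of the full sequence is recorded as unavailable in [FT2]. The system with fixed $N$ is studied in [FTa, Ta2].

Results up to the blow-up time are known for moderately interacting particles [ORT] and for deterministic Coulomb particles [NS].

### 1.3 New results

**Theorem 1 (existence).** *For $\kappa>0$, (3) has a unique global strong solution. For $\kappa=0$ and every $\chi,\theta,\lambda$, there is $\eta_*=\eta_*(\chi,\theta)>0$ such that a solution of class $(\frac32,\eta_*)$ exists for all $N\ge1/\eta_*$.*

Given a solution, define $\bar X^i$ by
$$d\bar X^i_t=\sqrt2\,dW^i_t+v_t(\bar X^i_t)\,dt,\qquad \bar X_0^i=X_0^i .$$
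These processes are i.i.d., and $\bar X^i_t$ has density $\rho_t$ (see Section 4).

**Theorem 2 (propagation of chaos).** *Let $\chi>0$ and $\theta,\lambda\ge0$ be arbitrary. Assume one of the following:*

* *(i) $T<T_*$;*
* *(ii) $T=T_*=\infty$, $\lambda>0$, and $\|\rho_t\|_\infty\to0$ as $t\to\infty$.*

*Fix $q$ and $\eta_*$. There are constants $C$ and $(C_k)_{k\ge1}$ with the following property. For all $N\ge2$, all $\kappa\in[0,1/N]$, every solution of class $(q,\eta_*)$ and every $k$, with probability at least $1-C_kN^{-k}$, we have $\zeta>t$ for all finite $t\le T$, and*
$$\max_{1\le i\le N}\ \sup_{t\le T}\ \frac{|X_t^i-\bar X^i_t|}{\sqrt{1+t}}\le C\,\frac{(\log N)^9}{\sqrt N}. \tag{4}$$

**Theorem 3 (dispersal).** *Let $\lambda>0$ and $\theta\ge0$. Then $T_*=\infty$ and $\|\rho_t\|_\infty\le C/(1+t)$ in each of the following cases, where conditions on $c_0$ are omitted if $\theta=0$:*

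* *(a) $\chi<8\pi$, $\int\rho_0\log(1+|x|)\,dx<\infty$ and $c_0\in H^1$;*
* *(b) $\chi$ is arbitrary and $\|\rho_0\|_2+\|\nabla c_0\|_4\le\delta_0$, for a suitable $\delta_0(\chi,\theta,\lambda)>0$.*

*In both cases (4) therefore holds with $T=\infty$.*

Some comments follow.

* By (4) and Hoeffding's inequality, $\int\varphi(x/\sqrt{\langle t\rangle})\,d(\mu_t-\rho_t)=O((\log N)^9/\sqrt N)$ with high probability for bounded Lipschitz $\varphi$, with constants independent of $t\le T$. The exponent $1/2$ is optimal already at $t=0$. Estimate (20) below also controls the density almost down to the interparticle distance.
* For supercritical data, the particles do not collapse before any $T<T_*$, except with superpolynomially small probability.
* Replacing $\chi/N$ by $\chi/(N-1)$ only adds a negligible term in (16). So, for our initial data, Theorem 2 also applies to the solutions built in [FT1].
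* Global existence for $\chi<8\pi$ goes back to Calvez and Corrias [CC]. For $\theta>0$, the decay in (a) appears to be new. Boundedness in the full subcritical range was obtained only recently, for radial solutions [Rad].

We do not prove uniqueness for (3) when $\kappa=0$, or anything after $T_*$. Unlike [FT1], we require $\rho_0$ to be bounded and $c_0$ to be Lipschitz.

### 1.4 Method

The interaction scales like the diffusion, which is why earlier estimates need $\chi$ small. We replace smallness of $\chi$ by smallness of the mass in a small disc. Until that mass becomes too large, Lemma 4 gives exponential bounds on the short-range force felt by each particle. A linear stability estimate then controls the long-range force and shows that the local mass stays small.

The two applications of Itô's formula in Lemma 4 adapt ideas of [FJ] and [FT1], and its Step 1 localizes a functional inequality of [FT1]. Semigroup estimates for mollified empirical measures appear in [ORT], and multiscale heat-kernel mollification appears in [NS].

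We often use the elementary bounds
$$|\nabla g_u|\le Cu^{-1/2}g_{2u},\qquad |\nabla g_{u+\kappa}(y)|\le C(u+|y|^2)^{-3/2}e^{-|y|^2/8(u+\kappa)} . \tag{5}$$

## 2. Close encounters

**Lemma 4.** *Let $1<q\le p<2$, $\alpha=2-p$, $H,A\ge1$, $A'\ge0$ and $\eta>0$. Let $\tau\le H$ be a stopping time. Suppose that $dX^i=\sqrt2\,dW^i+b_i\,dt$ on $[0,\tau]$, with $b_i$ progressively measurable and $\int_0^\tau|b_i|^q\,dt<\infty$ a.s. Set*
$$R_{ij}(t,u)=\big(u+|X^i_t-X^j_{t-\theta u}|^2\big)^{1/2},\qquad S_i(t)=\frac1N\sum_{j\neq i}\int_{I_t}R_{ij}^{-2-p}\,du .$$
*Assume that for all $i$ and a.e. $t<\tau$,*
$$|b_i(t)|\le \frac{A'}{\langle t\rangle}+z_i(t),\qquad z_i(t)=\frac AN\sum_{j\ne i}\int_{I_t}\omega_{ij}(t,u)\,R_{ij}^{-3}\,du,$$
*where $0\le\omega_{ij}\le1$ and $\frac1N\sum_{j\ne i}\omega_{ij}\le\eta$.*

*There is $K_0=K_0(A,q,\theta)$ such that, if $K_0\eta^{q-1}\le\alpha^2$, then for every $i$*
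$$z_i^p\le K_0\eta^{p-1}S_i,\qquad \mathbb E\exp\Big(\frac1K\int_0^\tau S_i\,dt\Big)\le2,\qquad\text{where } K=\frac{K_0}{\alpha^{2}}\big(H^{\alpha/2}+A'^{\,p}\big).$$

*Proof.* Constants depend only on $A,q,\theta$. Taking $K_0$ large, we may assume $6A\eta\le1$. By localization and monotone convergence, we may assume that $\sum_j\int_0^\tau|b_j|^q\,dt$ is bounded.

For $\gamma\in(0,1]$ put
$$w(r)=r^{-q}(r^2+\gamma^2)^{-(p-q)/2},\qquad \Phi(z)=w(1/z).$$
The function $-rw'/w$ is nondecreasing, with values in $[q,p]$. Hence $rw(r)$ decreases, $r^2w''\le6w$, and
$$k^q\Phi(z)\le\Phi(kz)\le k^p\Phi(z)\quad(k\ge1),\qquad \Phi(z)\le\min(z^p,\gamma^{q-p}z^q). \tag{6}$$
In particular $\Phi(z+z')\le4\Phi(z)+4\Phi(z')$. Let
$$S_i^\gamma=\frac1N\sum_{j\ne i}\int_{I_t}w(R_{ij})R_{ij}^{-2}\,du .$$
Fix $s\ge0$ and write $\mathbb E_s=\mathbb E[\,\cdot\mid\mathcal F_s]$. Integrals in $dt$ without limits run over $[s\wedge\tau,\tau]$. By (6), the random variable
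$$M=\max_j\mathbb E_s\int\Phi(|b_j|)\,dt$$
is finite.

**Step 1: the gain from small local mass.** Let $r>0$. If $R=R_{ij}\le r$, then $R^{-3}\le w(R)R^{-2}/(rw(r))$. If $R>r$, then $R^{-3}\le\max(r^2,u)^{-3/2}$, whose integral over $u>0$ is $3/r$. Therefore
$$z_i\le\frac{3A\eta}r+\frac{AS_i^\gamma}{rw(r)} .$$
Choosing $r=6A\eta/z_i$ gives $3\eta\,\Phi(z_i/6A\eta)\le S_i^\gamma$. By (6),
$$\Phi(z_i)\le C\eta^{q-1}S_i^\gamma. \tag{7}$$
The same computation with $w(r)=r^{-p}$ gives $z_i^p\le C\eta^{p-1}S_i$.

**Step 2: equal times.** Fix $i\ne j$ and $\ell>0$. Put $Z=X^i-X^j$, $d_t=(|Z_t|^2+\ell^2)^{1/2}$ and $\beta=|b_i|+|b_j|$. Let
$$\varphi(y)=\int_0^{d}rw(r)\,dr,\qquad d=(|y|^2+\ell^2)^{1/2}.$$
Then $\nabla\varphi=y\,w(d)$ is bounded and $\Delta\varphi\ge\alpha w(d)$. Since $rw(r)\le r^{\alpha-1}$, we also have $|\varphi(y)-\varphi(y')|\le|y-y'|^\alpha/\alpha$. Itô's formula gives
$$2\alpha\,\mathbb E_s\!\int w(d_t)\,dt\le\alpha^{-1}\mathbb E_s|Z_\tau-Z_{s\wedge\tau}|^\alpha+\mathbb E_s\!\int\beta\,d_t\,w(d_t)\,dt .$$
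Distinguishing $d\le\alpha/\beta$ from $d>\alpha/\beta$, we find
$$\beta\, d\,w(d)\le\alpha w(d)+\alpha\Phi(\beta/\alpha)\le\alpha w(d)+\alpha^{-1}\Phi(\beta).$$
The Brownian part of the increment of $Z$ has $\alpha$-th moment at most $CH^{\alpha/2}$. For its drift part, use
$$y^\alpha\le H^{\alpha/2}+H^{(1-p)/2}y,\qquad H^{(1-p)/2}\beta\le H^{-p/2}+2\Phi(\beta).$$
The second inequality holds because $\Phi(z)/z$ increases and $\Phi(H^{-1/2})\ge H^{-p/2}/2$. Together they give $(\int\beta\,dt)^\alpha\le2H^{\alpha/2}+2\int\Phi(\beta)\,dt$. We conclude that
$$\mathbb E_s\int w(d_t)\,dt\le C\alpha^{-2}(H^{\alpha/2}+M). \tag{8}$$

**Step 3: memory.** We claim that
$$\mathbb E_s\int S_i^\gamma\,dt\le C\alpha^{-2}(H^{\alpha/2}+M). \tag{9}$$
If $\theta=0$, then $\int_0^\infty w(R_{ij})R_{ij}^{-2}\,du\le2w(|Z_t|)$, and (9) follows from (8) as $\ell\downarrow0$.

Let $\theta>0$. For $t'\le t$ put
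$$d_{t,t'}=\big(|X_t^i-X_{t'}^j|^2+16(t-t')+\ell^2\big)^{1/2},\qquad \Psi_t=\int_0^tw(d_{t,t'})\,dt' .$$
Then $0\le\Psi_t\le2H^{\alpha/2}/\alpha$. For $d=(|y|^2+16t+\ell^2)^{1/2}$ we have
$$(\partial_t+\Delta_y)w(d)\le(-8+6)\frac{w(d)}{d^2},\qquad|\nabla_yw(d)|\le\frac{2w(d)}{d}.$$
Apply Itô's formula in $t$ for fixed $t'$ and integrate over $t'$. All stochastic integrands are bounded because $\ell>0$. The drift of $\Psi$ is at most
$$w(d_t)-2\int_0^t\frac{w(d_{t,t'})}{d_{t,t'}^2}\,dt'+2|b_i(t)|\int_0^t\frac{w(d_{t,t'})}{d_{t,t'}}\,dt' .$$
Let $r=1/(2|b_i(t)|)$. The part of the last term where $d_{t,t'}\le r$ is absorbed by half of the negative term. For $d>r$ we have $w(d)\le w(r)(r/d)^q$, so the other part is at most
$$r^{q-1}w(r)\int_0^\infty\max(r^2,u)^{-(1+q)/2}\,du\le Cw(r)\le C\Phi(|b_i(t)|).$$
Hence
$$\mathbb E_s\int\!\!\int_0^t\frac{w(d_{t,t'})}{d_{t,t'}^2}\,dt'\,dt\le\frac{2H^{\alpha/2}}\alpha+\mathbb E_s\int w(d_t)\,dt+CM .$$
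Insert (8), let $\ell\downarrow0$ and substitute $t'=t-\theta u$. At $\ell=0$, $d_{t,t'}$ is comparable to $R_{ij}(t,u)$. Averaging over $j$ proves (9).

**Step 4: absorption.** By (7) and (9),
$$M\le CA'^{\,p}+C\eta^{q-1}\alpha^{-2}(H^{\alpha/2}+M).$$
For $K_0$ large, the coefficient of $M$ is at most $1/2$. Since $M$ is finite, $M\le C(A'^{\,p}+H^{\alpha/2})$. Return to (9) and let $\gamma\downarrow0$. This gives $\mathbb E_s\int S_i\,dt\le K/2$ for every $s$.

Finally, expand the $m$-th power over ordered times and condition successively (Khasminskii's argument). We obtain $\mathbb E(\int_0^\tau S_i\,dt)^m\le m!\,(K/2)^m$, and summing the exponential series completes the proof. ∎

## 3. Proof of Theorem 1

For $\kappa>0$ the drift is bounded. It is Lipschitz in the past trajectory, with a locally integrable Lipschitz constant. So there is a unique global strong solution $X^\kappa$.

For $n\ge1$ define
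$$m_n(x^1,\dots,x^N)=\sup_y\frac1N\sum_je^{-n|y-x^j|^2/16},\qquad\tau_n^\kappa=\inf\{t:m_n(X_t^\kappa)\ge\eta\}.$$
The times $\tau_n^\kappa$ are nondecreasing in $n$. Let $\kappa\le1/n$ and split the integral in (3) at $u=1/n$. By (5), Lemma 4 applies on $[0,\tau^\kappa_n\wedge H]$ with $p=q=\frac32$ and
$$\omega_{ij}=\mathbf 1_{u<1/n}\,e^{-n|X_t^i-X^j_{t-\theta u}|^2/16}.$$
Here $A$ depends only on $\chi$, while $A'$ depends also on $n,H,c_0$. Fix $\eta=\eta(\chi,\theta)$ small enough for the lemma. Then
$$\sup_{0<\kappa\le1/n}\mathbb E\int_0^{\tau_n^\kappa\wedge H}\big(S_i+|b_i|^{3/2}\big)\,dt<\infty\qquad\text{for all }n,H. \tag{10}$$

Thus the laws of $\big(W,(X^\kappa_{\cdot\wedge\tau^\kappa_n},\tau_n^\kappa)_{n\ge1}\big)$ are tight, with the times valued in $[0,\infty]$. By Skorokhod's theorem we may assume a.s. convergence along a sequence $\kappa\downarrow0$. The limiting times $\tau_n$ are nondecreasing and the limiting paths are consistent. They define a process $X$ up to each $\tau_n$, with $m_n(X_{\tau_n})\ge\eta$ when $\tau_n<\infty$. Put $\zeta=\sup_n\tau_n$.

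Independence of future Brownian increments from the past passes to the limit. So $W$ is a Brownian motion for the usual augmentation of the filtration generated by $(W_t,X_{t\wedge\tau_n},t\wedge\tau_n)_{n\ge1}$.

The integrands $\mathbf 1_{t<\tau_n^\kappa}\nabla g_{u+\kappa}(X^{\kappa,i}_t-X^{\kappa,j}_{t-\theta u})$ converge almost everywhere. On $\{u\ge1\}$ they are dominated by $Cu^{-3/2}$. On $\{u\le1,\ t\le H\}$ they are bounded in $L^{7/6}(d\mathbb P\,dt\,du)$, by (5) and (10). They therefore converge in $L^1$, and (3) holds with $\kappa=0$ up to each $\tau_n$. Fatou's lemma gives the $L^{3/2}$ bound on $b_i$.

Put $\eta_*=\eta/2$ and let $N\ge1/\eta_*$. The initial points are distinct, so $m_n(X_0)\to1/N<\eta$. Hence $\tau_n>0$ for large $n$. If $\zeta<\infty$ and $r>0$, then for large $n$
$$\sup_x\mu_{\tau_n}(B(x,r/2))\ge\eta-e^{-nr^2/64}>\eta_* .$$
By continuity, some disc of radius $r$ has mass at least $\eta_*$ shortly before $\tau_n$. ∎

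## 4. Estimates for the limit equation

In Sections 4–6 we assume the hypotheses of Theorem 2. Constants may depend on the parameters, on $\rho,c_0,q,\eta_*$, and on $T$ if it is finite. They do not depend on $N$, $\kappa$ or $t$.

For $t\le T$ and $u\in I_t$,
$$\langle t-\theta u\rangle+u\ge\frac{\langle t\rangle+u}{1+\theta},\qquad \|a_t\|_\infty+\int_0^\infty\frac{e^{-\lambda u}u^{-1/2}}{\langle t\rangle+u}\,du\le\frac C{\langle t\rangle}. \tag{11}$$
The second bound holds because $T<\infty$ or $\lambda>0$.

**Lemma 5.** *Let $f\ge0$ be bounded on an interval $J\subset[0,\infty)$, and let $z\in\mathbb R$. Suppose that for $t\in J$*
$$f(t)\le\delta+A\int\big(|t-s|^{-1/2}+|z-s|^{-1/2}\big)f(s)\,\frac{ds}{\langle s\rangle},$$
*where the integral is always over $J\cap[0,t]$, or always over $J\cap[t,\infty)$. Then $\sup f\le C(A)\,\delta$.*

*Proof.* Splitting at $|z-s|=1$ and using Hölder's inequality gives
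$$\sup_z\int_E|z-s|^{-1/2}\frac{ds}{\langle s\rangle}\le C\big(\|\langle\cdot\rangle^{-1}\|_{L^3(E)}+\|\langle\cdot\rangle^{-1}\|_{L^{3/2}(E)}\big).$$
Split $[0,\infty)$ into $n(A)$ intervals on which this is at most $1/(4A)$. On each in turn, absorb its own contribution into the left side. ∎

**Lemma 6.** *There is $L$ such that $\|\rho_t\|_\infty\le L/\langle t\rangle$ for $t\le T$. Moreover $\|v_t\|_\infty\le C/\langle t\rangle$ and $\int_0^T\operatorname{Lip}(v_t)\,dt<\infty$.*

*Proof.* The first claim needs proof only in case (ii). Let $m(t)=1/t+\sup_{s\ge t}\|\rho_s\|_\infty$. By (2), $\|v_s\|_\infty\le Cm(t)$ for $s\ge2t\ge2$. Duhamel's formula over a time $r\le2t$ gives
$$m(4t)\le\frac1t+\frac1r+C\sqrt r\,m(t)^2 .$$
Take $r=\min(2t,m(t)^{-4/3})$. Since $m(t)\to0$, for large $t$ we get
$$m(4t)\le C/t+Cm(t)^{4/3}\le C/t+m(t)/8 .$$
Hence $tm(t)$ is bounded for $t\ge1$.

In both cases it follows that $\|g_u*\rho_s\|_\infty\le C/(\langle s\rangle+u)$. The bound on $v$ follows from (5) and (11).

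Duhamel's formula on $[s/2,s]$ gives $[\rho_s]_{C^{1/2}}\le Cs^{-1/4}\langle s\rangle^{-1}$. Hence
$$\|\nabla^2g_u*\rho_s\|_\infty\le C\min\big(u^{-3/4}s^{-1/4}\langle s\rangle^{-1},\,u^{-2}\big).$$
This is integrable against $e^{-\lambda u}\,du\,ds$ on $(0,\infty)\times(0,T)$. For $\theta>0$ we also have $\operatorname{Lip}(a_t)\le Ct^{-1/2}e^{-\lambda t/\theta}$. The last claim follows. ∎

So $\bar X^i$ is a well-defined strong solution. Its law is $\rho_t$, by uniqueness for the linear Duhamel equation with bounded drift $v$. The same bounds show that $v$ is continuous and $\operatorname{Lip}(v_t)$ is locally bounded for $t>0$.

**Lemma 7.** *Fix a finite $t\le T$, $u>0$ and $x\in\mathbb R^2$. The equation*
$$\partial_sh+\Delta h+v_s\cdot\nabla h=0\quad(0<s<t),\qquad h_t=g_u(x-\cdot),$$
*has a classical solution such that, with $r=t-s+u$,*
$$|h_s(y)|+r^{1/2}|\nabla h_s(y)|\le Cg_{2r}(x-y).$$

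*Proof.* Solve
$$h_s=g_r(x-\cdot)+\int_s^tg_{s'-s}*(v_{s'}\cdot\nabla h_{s'})\,ds'$$
by Picard iteration. By (5) and the semigroup property, the series converges and
$$f(s)=r^{1/2}\sup_y\frac{|\nabla h_s(y)|}{g_{2r}(x-y)}$$
is bounded. Using $r^{1/2}\le(s'-s)^{1/2}+(t-s'+u)^{1/2}$, we obtain
$$f(s)\le C+C\int_s^t\big((s'-s)^{-1/2}+(t-s')^{-1/2}\big)f(s')\,\frac{ds'}{\langle s'\rangle}.$$
Lemma 5 gives $f\le C$, and the integral equation then bounds $h$. The source $v\cdot\nabla h$ is continuous, and Hölder in space locally uniformly in $s>0$. So $h$ is classical. ∎

## 5. Proof of Theorem 2 up to time $N^3$

We may assume that $N$ is large. An event is *overwhelming* if its complement has probability at most $C_kN^{-k}$ for every $k$. Put
$$\Lambda=\log N,\qquad\varepsilon=\frac{\Lambda^3}{\sqrt N},\qquad U_t=\varepsilon^2\langle t\rangle,\qquad T_N=T\wedge N^3,\qquad\nu_t=\mu_t-\rho_t .$$
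Take $\alpha=1/\Lambda$ and $p=2-\alpha$, so that $N^\alpha=e$. Define
$$\tau=T_N\wedge\inf\{t<\zeta:\ \langle t\rangle\,\|g_{U_t}*\mu_t\|_\infty\ge2L\}.$$
Before $\tau\wedge\zeta$, every disc of radius $\varepsilon$ has mass at most $C\varepsilon^2<\eta_*$. By the definition of a solution, $\tau<\zeta$. On $\{\tau>0\}$ we have
$$\|g_u*\mu_s\|_\infty\le\frac C{\langle s\rangle+u}\qquad(s\le\tau,\ u\ge U_s/8). \tag{12}$$
On $\{\tau=0\}$ the time integrals below vanish, and (12) is not needed.

### Step 1: the short-range force

For $t<\tau$, split the integral in (3) at $u=U_t$. By (5), (11) and (12), the part $u\ge U_t$ together with $a_t$ is at most $C/\langle t\rangle$. Since $\kappa\le U_t$, the part $u<U_t$ is bounded by the quantity $z_i$ of Lemma 4, with
$$\omega_{ij}=\mathbf 1_{u<U_t}\exp\big(-|X_t^i-X^j_{t-\theta u}|^2/16U_t\big).$$
For $u<U_t$, (11) and (12) give
$$\frac1N\sum_{j\neq i}\omega_{ij}\le CU_t\|g_{4U_t}*\mu_{t-\theta u}\|_\infty\le C\varepsilon^2. \tag{13}$$
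Lemma 4 therefore applies with $H=N^3$, $\eta=C\varepsilon^2$ and $K\le C\Lambda^2$. On an overwhelming event, $\int_0^\tau S_i\,dt\le C\Lambda^4$ for all $i$. On that event
$$\max_i\|z_i\|_{L^p(0,\tau)}\le C\varepsilon^{2-2/p}\Lambda^{4/p}\le C\varepsilon\Lambda^2. \tag{14}$$

By Hölder's inequality, (14) implies $\int_s^t|b_i|\le C(t-s+N^{-20})^{1/2}$ for $s\le t\le\tau$. For the Brownian parts, use Gaussian tail bounds and a union bound over a grid of mesh $N^{-20}$ in $[0,N^3]$. On an overwhelming event we get
$$|X^i_t-X^i_s|\le\Lambda\,(t-s+N^{-20})^{1/2}\qquad(s\le t\le\tau,\ i\le N). \tag{15}$$

### Step 2: the error in the drift

Define the long-range error
$$\mathcal E(t)=\chi\int_{I_t\cap[U_t,N^4]}e^{-\lambda u}\,\|\nabla g_{u+\kappa}*\nu_{t-\theta u}\|_\infty\,du .$$
It is bounded on $[0,\tau]$. Comparing (2) and (3) gives, for a.e. $t<\tau$,
$$|b_i(t)-v_t(X_t^i)|\le z_i(t)+\mathcal E(t)+C\varepsilon\langle t\rangle^{-1/2}. \tag{16}$$
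Indeed, the four remaining contributions are:

* the missing term $j=i$ for $u\ge U_t$, at most $C/(N\sqrt{U_t})$;
* the part $u<U_t$ of $v_t$, at most $C\sqrt{U_t}/\langle t\rangle$;
* the replacement of $g_u$ by $g_{u+\kappa}$ in the part $u\ge U_t$ of $v_t$, at most $C\kappa/(\sqrt{U_t}\langle t\rangle)$;
* the parts $u>N^4$, at most $CN^{-2}$.

Each is at most $C\varepsilon\langle t\rangle^{-1/2}$ for $t\le N^3$.

### Step 3: the noise

Consider the grid of pairs $(t,u)$ with $t\in N^{-20}\mathbb Z\cap[0,T_N]$ and $u\in2^{\mathbb Z}\cap[U_t/8,N^4]$. It has polynomially many points, and on it $(\langle t\rangle+u)/u\le N$. Fix a grid point. With $h=h^x$ from Lemma 7, let
$$\xi(x)=\int h_0\,d\nu_0+\frac{\sqrt2}N\sum_j\int_0^{t\wedge\tau}\nabla h_s(X_s^j)\cdot dW_s^j .$$
We have $\int h_t\,d\rho_t=\int h_0\,d\rho_0$. Itô's formula therefore gives, a.s. on $\{t\le\tau\}$ and for a.e. $x$,
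$$g_u*\nu_t(x)=\xi(x)+\frac1N\sum_j\int_0^t\nabla h_s(X_s^j)\cdot\big(b_j(s)-v_s(X^j_s)\big)\,ds. \tag{17}$$

Put $\sigma=(Nu(\langle t\rangle+u))^{-1/2}$ and $r=t-s+u$. Lemma 7 gives $|\nabla h_s(y)|^2\le Cr^{-2}g_r(x-y)$. So the bracket of the martingale in $\xi(x)$ is at most
$$\frac CN\int_0^{t\wedge\tau}r^{-2}\,g_r*\mu_s(x)\,ds .$$
By (12) this is at most $C\sigma^2$. Its integral in $x$ is at most $C/(Nu)$.

The term $\int h_0\,d\nu_0$ is a sum of independent centered variables, each bounded by $C/(Nu)\le C\sigma$. Its variance is at most $C(Nu)^{-1}g_{t+u}*\rho_0(x)$, which satisfies the same two bounds as the bracket.

Let $m=\lceil\Lambda\rceil$. The Burkholder–Davis–Gundy and Rosenthal inequalities for $m$-th moments hold with constant $(Cm)^m$. They yield
$$\mathbb E\|\xi\|_{L^m(dx)}^m\le(Cm)^m\,\frac{\sigma^{m-2}}{Nu}.$$
Since $\|g_u*\xi\|_\infty\le u^{-1/m}\|\xi\|_m$, we get $\mathbb E\|g_u*\xi\|_\infty^m\le N(Cm\sigma)^m$. By Markov's inequality, the bound
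$$\|g_u*\xi\|_\infty\le\Lambda^2\sigma \tag{18}$$
fails with probability at most $N(C/\Lambda)^m$. Thus (18) holds at all grid points on an overwhelming event.

From now on we work on the event where (14), (15) and (18) hold.

### Step 4: stability

Let $(t,u)$ be a grid point with $t\le\tau$, and insert (16) in (17). We first treat $z_j$. Put $d_j^2=u+|x-X^j_t|^2$. Lemma 7 and (15) give
$$|\nabla h_s(X^j_s)|\le C(r+|x-X_s^j|^2)^{-3/2}\le C\Lambda^3(t-s+d_j^2)^{-3/2}.$$
The norm of the right side in $L^{p/(p-1)}(0,t)$ is at most $C\Lambda^3d_j^{-2-\alpha/p}$. Because $d_j^2\ge1/N$, this is at most $C\Lambda^3d_j^{-2}$. By (12),
$$\frac1N\sum_jd_j^{-2}\le C\int_u^\infty g_{u'}*\mu_t(x)\,\frac{du'}{u'}\le\frac{C\Lambda}{\langle t\rangle+u}.$$
By (14), the $z_j$ therefore contribute at most $C\varepsilon\Lambda^6/(\langle t\rangle+u)$ to (17).

For the other two terms in (16), use
$$\int|\nabla h_s|\,d\mu_s\le \frac{Cr^{-1/2}}{\langle t\rangle+u},\qquad \int_0^t(t-s)^{-1/2}\langle s\rangle^{-1/2}\,ds\le\pi .$$

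We deduce that for all $t\le\tau$ and all $u\in[U_t/2,N^4]$,
$$\|g_u*\nu_t\|_\infty\le\frac{C\Lambda^2}{\sqrt{Nu(\langle t\rangle+u)}}+\frac C{\langle t\rangle+u}\Big(\varepsilon\Lambda^6+\int_0^t\frac{\mathcal E(s)\,ds}{\sqrt{t-s+u}}\Big). \tag{19}$$
To see this, take the last grid time $t'\le t$ and a dyadic $u'\in(u/4,u/2]$. Convolve (17) at $(t',u')$ with $g_{u-u'}$, and use (18) and the bounds just obtained. By (15) and the corresponding estimate $\mathbb E|\bar X_t-\bar X_{t'}|\le CN^{-10}$, replacing $t'$ by $t$ costs at most $Cu^{-3/2}\Lambda N^{-10}\le N^{-8}$. This is absorbed in the term $\varepsilon\Lambda^6/(\langle t\rangle+u)$.

Now insert $\|\nabla g_{u+\kappa}*\nu_s\|_\infty\le Cu^{-1/2}\|g_{u/2}*\nu_s\|_\infty$ and (19) in the definition of $\mathcal E$. For $s\le t-\theta u$ we have $t-\theta u-s+u\ge(t-s)/(1+\theta)$. Using also (11) and $\int_{U_t}^{N^4}du/u\le C\Lambda$, we obtain
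$$\mathcal E(t)\le\frac{C\varepsilon\Lambda^6}{\langle t\rangle^{1/2}}+\frac C{\langle t\rangle}\int_0^t\frac{\mathcal E(s)}{\sqrt{t-s}}\,ds .$$
Lemma 5, applied to $\langle t\rangle^{1/2}\mathcal E(t)$, gives $\mathcal E(t)\le C\varepsilon\Lambda^6\langle t\rangle^{-1/2}$. So (19) becomes
$$\|g_u*(\mu_t-\rho_t)\|_\infty\le\frac{C\Lambda^2}{\sqrt{Nu(\langle t\rangle+u)}}+\frac{C\Lambda^9}{\sqrt N(\langle t\rangle+u)}\qquad(t\le\tau,\ U_t/2\le u\le N^4). \tag{20}$$

### Step 5: conclusion

Take $t=\tau$ and $u=U_\tau$ in (20). Then
$$\langle\tau\rangle\|g_{U_\tau}*\mu_\tau\|_\infty\le L+C/\Lambda+C\Lambda^9/\sqrt N<2L .$$
Hence $\tau=T_N$, and so $\zeta>T_N$. Lemma 6, Gronwall's inequality, (14) and (16) give
$$|X^i_t-\bar X^i_t|\le C\int_0^t|b_i(s)-v_s(X^i_s)|\,ds\le C\varepsilon\Lambda^6\langle t\rangle^{1/2}\qquad(t\le T_N). \tag{21}$$
Since $\varepsilon\Lambda^6=\Lambda^9/\sqrt N$, this proves Theorem 2 in case (i). ∎

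## 6. Proof of Theorem 2 after time $N^3$

Assume (ii). At late times the range of the interaction is much smaller than the size of the cloud, so the whole interaction can be treated as short-range. Put
$$\beta=\sqrt\lambda/2,\qquad\mathfrak m(t)=\sup_x\int e^{-\beta|x-y|}\,\mu_t(dy).$$
Fix a small $\eta<\eta_*/2$, independent of $N$. On $\{\tau<N^3\}$ let $\tau'=\tau$. On $\{\tau=N^3\}$ let
$$\tau'=\inf\{t\in[N^3,\zeta):\mathfrak m(t)\ge\eta\}.$$
If $\tau=N^3$ and $\zeta<\infty$, a sufficiently small disc of mass $\eta_*$ can occur only after time $N^3$, and it forces $\mathfrak m>\eta$. Thus $\tau'<\zeta$ whenever $\zeta<\infty$.

For $N^3<t<\tau'$, (5) and $\kappa\le1$ give $|b_i|\le C/\langle t\rangle+z_i$, where now
$$\omega_{ij}=\exp\big(-\lambda u/2-\beta|X^i_t-X^j_{t-\theta u}|\big).$$
We check that $\frac1N\sum_{j\ne i}\omega_{ij}\le e^{-\lambda u/2}\mathfrak m(s)\le\eta$, where $s=t-\theta u$. This is clear if $s\ge N^3$. If $s<N^3$, then (12) and a covering by unit discs give $\mathfrak m(s)\le C(\varepsilon^2+\langle s\rangle^{-1})$. Since $e^{-\lambda u/2}\langle s\rangle^{-1}\le C\langle t\rangle^{-1}$, the bound holds for large $N$.

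For $t<\tau$ we keep the weights of (13). If $\eta$ is small enough, Lemma 4 applies on $[0,\tau'\wedge H]$ for every $H\ge1$, with $p=\frac32$ and $K\le CH^{1/4}$. Hence
$$\mathbb P\Big(\int_0^{\tau'\wedge H}S_i\,dt>H^{1/3}\Big)\le2\exp(-H^{1/12}/C).$$
Sum this over $i$ and over $H=2^lN^3$, $l\ge0$. For $t>N^3$ we have $\omega_{ij}\le CR_{ij}^{-1/2}$, so $z_i\le CS_i$. Combining these facts with (21), on an overwhelming event,
$$|X_t^i-\bar X_t^i|\le C\Lambda^9N+Ct^{1/3}\le C\Lambda^9t^{1/3}\qquad(N^3\le t\le\tau',\ t<\infty). \tag{22}$$
Since $t^{1/3}\le\sqrt{t/N}$ for $t\ge N^3$, this is (4) up to time $\tau'$.

It remains to show that $\tau'=\infty$ on an overwhelming event. Let $Y^i=X_0^i+\sqrt2\,W^i$. By (22) and Lemma 6, $|X^i_t-Y_t^i|\le t^{2/5}$ for $N^3\le t\le\tau'$. On an overwhelming event, each $Y^i$ oscillates by at most $n^{2/5}$ on $[n,n+1]$, for all integers $n\ge N^3$.

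Suppose that these events occur and $\tau'<\infty$. Then at least $l=\lceil\eta N/2\rceil$ particles lie in a disc of radius $\beta^{-1}\log(2/\eta)$ at time $\tau'$. For $n=\lfloor\tau'\rfloor$, some $l$ of the points $Y_n^i$ then lie within $5n^{2/5}$ of one another. The $Y_n^i$ are independent, with densities at most $1/(4\pi n)$. So the probability that this happens for some $n$ is at most
$$\sum_{n\ge N^3}2^N\big(Cn^{-1/5}\big)^{l-1}\le e^{-N}$$
for large $N$. Thus $\tau'=\zeta=\infty$ on an overwhelming event. ∎

## 7. Proof of Theorem 3

By Lemma 6 it suffices to show that $T_*=\infty$ and $\|\rho_t\|_\infty\to0$.

### Case (b)

The heat-kernel estimates applied to (2) give, for $m\in\{2,\infty\}$ and $0<r\le t<T_*$,
$$\|v_t\|_4\le\|a_t\|_4+C\int_{I_t}e^{-\lambda u}u^{-3/4}\|\rho_{t-\theta u}\|_2\,du, \tag{23}$$
$$\|\rho_t\|_m\le\|g_r*\rho_{t-r}\|_m+Cr^{1/4}\sup_{t-r\le s\le t}\|\rho_s\|_m\|v_s\|_4. \tag{24}$$
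In particular, a bound on $\|\rho\|_2$ gives a bound on $\|v\|_4$. Taking $m=\infty$ and $r$ small then gives a bound on $\|\rho\|_\infty$.

As long as $\|\rho\|_2\le2\delta_0$, we have $\|v\|_4\le C\delta_0$. Since $\|g_r\|_2\le\frac12r^{-1/2}$, (24) with $r=\min(t,\delta_0^{-2})$ gives
$$\|\rho_t\|_2\le\delta_0+C\delta_0^{3/2}<2\delta_0 .$$
By continuity this bound persists. So $\rho$ is bounded and $T_*=\infty$.

Let $\delta=\limsup_{t\to\infty}\|\rho_t\|_2\le2\delta_0$. By (23), $\limsup\|v_t\|_4\le C\delta$. If $\delta>0$, (24) with $r=\delta^{-2}$ gives $\delta\le\delta/2+C\delta^{3/2}$, which is impossible for small $\delta_0$. Hence $\|v_t\|_4\to0$. Now (24) gives $\limsup\|\rho_t\|_\infty\le1/(4\pi r)$ for every $r$, as required.

### Case (a)

We show that the solution eventually satisfies the hypothesis of (b). Let $\Gamma_\lambda=\int_0^\infty e^{-\lambda u}g_u\,du$ be the kernel of $(\lambda-\Delta)^{-1}$. Then
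$$\nabla\Gamma_\lambda(x)=-\frac{x}{2\pi|x|^2}\,k(\lambda|x|^2),\qquad k(z)=\int_0^\infty e^{-s-z/4s}\,ds\in[0,1].$$

**Lemma 8.** *If $\chi<8\pi$, there is $C(\chi)$ such that for all $\lambda>0$ and all probability densities $\rho$ with $\sqrt\rho\in H^1$,*
$$\int\rho\,|\nabla\log\rho|^2\le C(\chi)\int\rho\,|\nabla\log\rho-\chi\nabla\Gamma_\lambda*\rho|^2 .$$

*Proof.* Suppose not. After rescaling, there are $\lambda_n>0$ and $f_n=\sqrt{\rho_n}$ such that, with $K_n=\nabla\Gamma_{\lambda_n}$,
$$\|f_n\|_2=\|2\nabla f_n\|_2=1,\qquad\|2\nabla f_n-\chi f_n\,K_n*f_n^2\|_2\to0 .$$
For every $r>0$ we have $\|K_n*f_n^2\|_\infty\le C(r^{-1}+r^{1/3}\|f_n\|_6^2)$. So $f_n$ does not tend to zero in $L^6$.

By Lions' lemma [Li], a bounded sequence in $H^1(\mathbb R^2)$ that does not tend to zero in $L^6$ has a subsequence whose translates converge weakly to some $f\ne0$. Pass to these translates, and assume also that $\lambda_n$ converges in $[0,\infty]$. Then $f_n\to f$ in $L^6_{\rm loc}$ and $K_n\to K$ in $L^{3/2}_{\rm loc}$, where $K$ is odd and $|K(x)|\le1/(2\pi|x|)$. The uniform decay of the kernels gives $K_n*f_n^2\to K*f^2$ pointwise and boundedly.

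So $\rho=f^2$ has mass $m\in(0,1]$ and satisfies $\nabla\rho=\chi\rho\,K*\rho$. Test this equation against $x\varphi(x/R)$, where $\varphi$ is a smooth cutoff equal to $1$ near $0$. Symmetrize the right side and let $R\to\infty$. Dominated convergence gives
$$2m=-\frac\chi2\iint(x-y)\cdot K(x-y)\,\rho(x)\rho(y)\,dx\,dy\le\frac{\chi m^2}{4\pi}.$$
This contradicts $\chi<8\pi$. ∎

For $0<t<T_*$ the solution is smooth, with derivatives in $L^2$. Since $v$ is bounded on compact subintervals of $[0,T_*)$, the logarithmic moment stays finite there. We use the standard free energy identity (see [CC]) $F'=-D$, where
$$F=\int\rho\log\rho-\chi\int\rho c+\frac\chi2\int\big(|\nabla c|^2+\lambda c^2\big),\qquad D=\int\rho\,|\nabla\log\rho-\chi\nabla c|^2+\chi\theta\|\partial_tc\|_2^2 .$$

**The total dissipation grows sublinearly.** For $R\ge1$ let $\ell_R=\int\rho\log(R^2+|x|^2)$. Minimizing over $c$ gives $F\ge\int\rho\log\rho-\frac\chi2\int\rho\,\Gamma_\lambda*\rho$. Also $\Gamma_\lambda(x)\le C+\frac1{2\pi}\log(1+1/|x|)$. The logarithmic Hardy–Littlewood–Sobolev inequality [CL] states that
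$$\int\rho\log\rho+2\iint\rho(x)\rho(y)\log|x-y|\,dx\,dy\ge-C$$
for probability densities with finite entropy and logarithmic moment. Jensen's inequality gives $\int\rho\log\rho\ge-2\ell_1-\log\pi$. Together these yield
$$F\ge\Big(1-\frac\chi{8\pi}\Big)\int\rho\log\rho-C(1+\ell_1)\ge-C(1+\ell_R).$$
By Cauchy–Schwarz, $|\ell_R'|\le\sqrt D/R$. So $G(t)=\int_0^tD$ satisfies $G(t)\le C_R+C\sqrt{tG(t)}/R$, with $C$ independent of $R$. Hence
$$G(t)\le 2C_R+C^2t/R^2\qquad(t<T_*,\ R\ge1). \tag{25}$$

**The dissipation controls $y=\|\rho\|_2^2$.** Write $\nabla c=\nabla\Gamma_\lambda*\rho-\psi$ with $\psi=\theta\nabla\Gamma_\lambda*\partial_tc$. Then $\|\psi\|_{H^1}^2\le CD$. For $r\ge2$, the planar Sobolev inequality $\|\psi\|_{2r}^2\le Cr\|\psi\|_{H^1}^2$ and interpolation give
$$\int\rho|\psi|^2\le\|\rho\|_{r/(r-1)}\|\psi\|_{2r}^2\le Cr\,y^{1/r}D .$$
Take $r=2\log(e+y)$. Ladyzhenskaya's inequality $\|f\|_4^2\le C\|f\|_2\|\nabla f\|_2$ for $f=\sqrt\rho$, together with Lemma 8, gives
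$$y\le C\int\rho\,|\nabla\log\rho|^2\le CD\log(e+y). \tag{26}$$

**Conclusion.** We have $\|\Delta c\|_2\le\|\rho-\theta\partial_tc\|_2$. By Ladyzhenskaya's inequality and (26),
$$y'=-2\|\nabla\rho\|_2^2-\chi\int\rho^2\Delta c\le Cy\|\Delta c\|_2^2\le Cy(y+D)\le CD\,y\log(e+y).$$
Thus $\log\log(e+y(t))\le C+CG(t)$. By (25), $y$ is bounded on bounded subsets of $[0,T_*)$. Since $\nabla c_0\in L^2\cap L^\infty$, (23) and (24) give $T_*=\infty$.

By (25), $G(t)=o(t)$, so there are times $t_n$ with $D(t_n)\to0$. By (26), $\|\rho_{t_n}\|_2\to0$. Moreover
$$\|\nabla c_{t_n}\|_4\le C\|(\rho-\theta\partial_tc)(t_n)\|_2\to0 .$$
For large $n$, case (b) applies to the solution restarted at $t_n$. ∎
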